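\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ThreeSUM}{\textsf{3SUM}}
\newcommand{\SUM}{\textsf{SUM}}
\newcommand{\LDT}{\textsf{LDT}}
\newcommand{\SubsetSum}{\textsf{SubsetSum}}
\newcommand{\ZeroTriangle}{\textsf{ZeroTriangle}}
\newcommand{\Conv}{\textsf{Convolution3SUM}}

\title{Threesomes, Sixsomes, and Optimal Decision Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\ThreeSUM{} asks whether some three of $n$ given reals add up to zero. Gr\o nlund and Pettie solved it with $O(n^{3/2}\sqrt{\log n})$ linear queries, each involving four inputs. Kane, Lovett, and Moran lowered the count to $O(n\log^2 n)$ using six inputs per query.

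In this paper we prove that the linear decision tree complexity of \ThreeSUM{} is $\Theta(n\log n)$. Our tree is deterministic and uses six inputs per query, and six are necessary. With five the depth is $\Omega(n\log^{1+c}n)$ for a constant $c>0$, and with four it is $n2^{\Omega(\sqrt{\log n})}$. More generally, for every fixed $k\ge3$, $k$-\SUM{} has $s$-linear decision trees of depth $O(n\log n)$ if and only if $s\ge 2k$.

Finally, we obtain tight bounds of $\Theta(kn\log(n/k))$ for $k$-\SUM{} throughout the range $2\le k\le n/2$, $\Theta(n^2)$ for \SubsetSum, and $\Theta(n^2\log n)$ for detecting a zero-weight triangle in an $n$-vertex graph.
\end{abstract}

\section{Introduction}

Sorting can be done with as few comparisons as a counting argument permits, up to a constant factor. We ask whether the same is true of \ThreeSUM{} and its relatives, and how elaborate the comparisons must be. The problems are as follows.

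\begin{description}
\item[$k$-\SUM:] Given $x\in\R^n$, decide whether $x_{i_1}+\cdots+x_{i_k}=0$ for some indices $i_1,\ldots,i_k$. Our results hold whether or not the indices are required to be distinct.
\item[$k$-\LDT:] The same question for $\alpha_0+\alpha_1x_{i_1}+\cdots+\alpha_kx_{i_k}=0$, where the $\alpha_j$ are fixed reals.
\item[\SubsetSum:] Given $x\in\R^n$, decide whether a nonempty set of its entries sums to zero.
\item[\Conv:] Given $x\in\R^n$, decide whether $x_i+x_j=x_{i+j}$ for some $i,j$.
\item[\ZeroTriangle:] Given real weights on the edges of a known graph, decide whether some triangle has total weight zero.
\end{description}

A node of a \emph{linear decision tree} branches three ways on the sign of $c+q(x)$, where $c$ is a real constant and $q$ a real linear form. The tree is \emph{$s$-linear} if every $q$ has at most $s$ terms. Trees are deterministic unless we say otherwise, and logarithms are base 2.

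\subsection{Algorithms, Decision Trees, and Lower Bounds}

The main theorem of Gr\o nlund and Pettie~\cite{GP} has two parts: a 4-linear \ThreeSUM{} tree of depth $O(n^{3/2}\sqrt{\log n})$, and algorithms that beat quadratic time by polylogarithmic factors. The algorithms were refined in~\cite{Freund,GS,Chan} and have now been superseded by truly subquadratic ones~\cite{AV,CIMY,Fast}. This paper concerns the first part. It gives no new running times.

Gold and Sharir~\cite{GS} reduced the depth to $O(n^{3/2})$ with randomization. Kane, Lovett, and Moran~\cite{KLM} then gave $2k$-linear trees of depth $O(kn\log^2n)$ for $k$-\SUM. They also obtained depth $O(n^2\log n)$ for \SubsetSum{} and $O(m\log^2m)$ for \ZeroTriangle{} on $m$ edges. To our knowledge these are the best previous bounds. See~\cite{KLM2,HKLM} for extensions to arbitrary hyperplane arrangements.

The region-counting argument of Dobkin and Lipton~\cite{DL} gives lower bounds of $\Omega(n\log n)$ for \ThreeSUM{} and $\Omega(n^2)$ for \SubsetSum. Erickson~\cite{Erickson} proved that $k$-linear trees for $k$-\SUM{} need depth $\Omega(n^{\lceil k/2\rceil})$, and Ailon and Chazelle~\cite{AC} extended his method to some $s>k$. Their bound is at most linear when $s\ge 2k-2$, which includes 4- and 5-linear trees for \ThreeSUM; see the discussion in~\cite{CIO}.

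\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|ll|ll}
$s$ & \multicolumn{2}{l|}{Lower bound} & \multicolumn{2}{l}{Upper bound}\\\hline
3 & $n^2$ & \cite{Erickson} & $n^2$ & folklore\\\hline
4 & $n2^{\Omega(\sqrt{\log n})}$ & \textbf{new} & $n^{3/2}\sqrt{\log n}$ & \cite{GP}\\
 & & & $n^{3/2}$, randomized & \cite{GS}\\\hline
5 & $n\log^{1+c}n$ & \textbf{new} & as for $s=4$ & \\\hline
$\ge6$ & $n\log n$ & \cite{DL} & $n\log^2n$ & \cite{KLM}\\
 & & & $n\log n$ & \textbf{new}\\\hline
\end{tabular}
\caption{\label{tab:results}The depth of $s$-linear decision trees for \ThreeSUM.}
\end{table}

\subsection{New Results}

We close the gap between the upper and lower bounds for \ThreeSUM. See Table~\ref{tab:results}.

\begin{theorem}\label{thm:main}
\ThreeSUM{} has a 6-linear decision tree of depth $O(n\log n)$, in which every query compares a sum of three inputs with zero or with another such sum. This depth is optimal among all linear decision trees.
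\end{theorem}

One would like to reach this depth in the 4-linear model of~\cite{GP}. That is impossible, even up to polylogarithmic factors.

\begin{theorem}\label{thm:four}
Every 4-linear decision tree for \ThreeSUM{} has depth $n2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

Five terms are not enough either. In fact we find the exact threshold for every $k\ge3$.

\begin{theorem}\label{thm:threshold}
Fix $k\ge3$. Every $k$-\LDT{} problem has a $2k$-linear decision tree of depth $O(n\log n)$. There is a $c=c(k)>0$ such that every $(2k-1)$-linear decision tree for $k$-\SUM{} has depth $\Omega(n\log^{1+c}n)$.
\end{theorem}

If one sum may be compared with a multiple of another, we also get the optimal dependence on $k$.

\begin{theorem}\label{thm:allk}
For $2\le k\le n/2$ the linear decision tree complexity of $k$-\SUM{} is $\Theta(kn\log(n/k))$, with absolute constants, and it is attained by a $2k$-linear tree. The linear decision tree complexity of \SubsetSum{} is $\Theta(n^2)$.
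\end{theorem}

\begin{theorem}\label{thm:others}
\ZeroTriangle{} on an $m$-edge graph has a 6-linear decision tree of depth $O(m\log m)$, which is optimal on complete graphs. \Conv{} has a 6-linear tree of optimal depth $O(n\log n)$. There are 8-linear trees that sort $X+Y$, for $|X|=|Y|=n$, in depth $O(n\log n)$, and that find the witnesses of an $n\times n$ $(\min,+)$-product in depth $O(n^2\log n)$.
\end{theorem}

\subsection{An Overview}

Our trees follow the plan of Kane, Lovett, and Moran~\cite{KLM}: sort a sample of $O(n)$ unresolved sums, infer the signs of half the others, and repeat. They pay $O(n\log n)$ queries in each of $O(\log n)$ rounds. However, all the rounds together can reveal only $O(n\log n)$ bits. We therefore run Fredman's weighted search~\cite{Fredman} against a single potential shared by all rounds, as in the framework of Chan and Zheng~\cite{CZ}, and the amortized cost of a round falls to $O(n)$. The potential also removes the need for randomness. A sample may fail, provided it fails on so few inputs that the failure itself reveals $\Omega(n)$ bits.

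Our lower bounds use an adversary with infinitesimals, as in~\cite{Erickson,AC}. The work lies in constructing inputs that have many nearly vanishing sums, but on which short queries cannot relate distant sums to one another.

Section~\ref{sect:lemmas} collects known tools. Section~\ref{sect:tree} proves Theorem~\ref{thm:main}, and Section~\ref{sect:ext} proves the other upper bounds. Section~\ref{sect:lower} proves the lower bounds for short queries, and Section~\ref{sect:conclusion} lists what remains open.

\section{Useful Lemmas}\label{sect:lemmas}

Let $Q$ be a finite set of linear forms on $\R^d$. A \emph{cell} is a maximal nonempty set of points on which each form in $Q$ has constant sign.

\begin{lemma}[Buck~\cite{Buck}; see {\cite[Lemma 2.1]{KLM}}]\label{lem:buck}
There are at most $(2e|Q|)^d$ cells.
\end{lemma}

Consider an algorithm whose queries all come from $Q$. A cell is \emph{live} if it agrees with the answers so far. A form in $Q$ is \emph{closed} if it has the same sign on all live cells, and \emph{open} otherwise. The \emph{potential} $\Phi$ is the logarithm of the number of live cells. It is nonnegative and never increases.

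\begin{lemma}[after Fredman~\cite{Fredman} and Chan and Zheng~\cite{CZ}]\label{lem:search}
Suppose $q_1,\ldots,q_r\in Q$ satisfy $\sgn q_1\ge\cdots\ge\sgn q_r$ on every live cell. Then all of them can be closed with at most $4+2\Delta$ queries, where $\Delta$ is the resulting drop in $\Phi$.
\end{lemma}

\begin{proof}
Let $j$ be the number of positive $q_i$, and let $j^*$ be a median of $j$ over the live cells. Querying $q_{j^*}$ and $q_{j^*+1}$, where they exist, tells us whether $j$ is less than, equal to, or greater than $j^*$. If $j\neq j^*$ then $\Phi$ has dropped by at least 1, and we repeat. The number of nonnegative $q_i$ is found in the same way.
\end{proof}

A set $T$ of forms \emph{settles} a form $h$ at $x$ if $\sgn h(x')=\sgn h(x)$ for every $x'$ that orders $T\cup\{0\}$ as $x$ does, ties included. The next lemma is the pigeonhole argument of~\cite{KLM}, in the form we need.

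\begin{lemma}[Kane, Lovett, and Moran~\cite{KLM}]\label{lem:klm}
For $d,w\ge1$ there is an integer $D=O(d\log(2w))$ with the following property. For any $x\in\R^d$ and any set $S$ of integer forms with $\ell_1$-norm at most $w$, some $T\subseteq S$ with $|T|\le D$ settles every member of $S$ at $x$.
\end{lemma}

\begin{proof}
The forms of $S$ that vanish at $x$ are settled by a basis chosen among them. Scan the positive forms in nondecreasing order of value, keeping a form only if those kept earlier do not settle it. Suppose $h_1,\ldots,h_{r+1}$ are the first $r+1$ forms kept, and put $g_i=h_{i+1}-h_i$. The $2^r$ subset sums of the $g_i$ are integer vectors of $\ell_1$-norm at most $2wr$. The number of such vectors is at most
\[
2^d\binom{2wr+d}{d}\le\bigl(2e(1+2wr/d)\bigr)^d,
\]
which is less than $2^r$ for $r=\lceil Cd\log(2w)\rceil$ and a large constant $C$. Two subset sums then coincide, so $\sum_{i\le j}\alpha_ig_i=0$ for some $j$ and some $\alpha_i\in\{-1,0,1\}$ with $\alpha_j=-1$. Hence
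\[
h_{j+1}=h_1+\sum_{i<j}(1+\alpha_i)g_i .
\]
The right side is positive wherever $0<h_1\le\cdots\le h_j$, so $h_{j+1}$ would not have been kept. Thus at most $r$ positive forms are kept. The negative forms are handled symmetrically.
\end{proof}

\begin{lemma}[after Dobkin and Lipton~\cite{DL}]\label{lem:count}
Let $H$ be a finite set of nonzero forms and $C$ a set of variables. Suppose that for each $i\in C$, $H$ contains, up to sign, $r$ distinct forms $x_i+g$ where $g$ involves no variable of $C$. Any linear decision tree that decides whether some form in $H$ vanishes has depth at least $|C|\log_3(r+1)$.
\end{lemma}

\begin{proof}
Fix the variables outside $C$ generically. The $r$ forms for $i$ cut the range of $x_i$ into $r+1$ intervals. Choosing a generic point in each product of intervals gives $(r+1)^{|C|}$ negative instances. The segment between any two of them contains a positive instance. Since the inputs reaching a leaf form a convex set, they all reach different leaves.
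\end{proof}

\section{An Optimal \ThreeSUM{} Decision Tree}\label{sect:tree}

Let $H$ be a set of $m\ge2$ integer forms on $\R^d$, each with $\ell_1$-norm at most $w$. We show how to find the sign of every $h\in H$ at an unknown point $x$. For \ThreeSUM, $H$ consists of the sums of three variables, so $d=n$, $m\le n^3$, and $w=3$.

Let $Q=H\cup(H-H)$ and take $D$ from Lemma~\ref{lem:klm}. The algorithm below works in rounds. At the start of a round, let $U$ be the set of open forms in $H$. Call a list $S\in U^{8D}$ \emph{bad} for a live cell if running Step 2.2 on $S$, with an input from that cell, would leave more than half of $U$ open. All queries come from $Q$, so badness depends only on the cell and can be determined without queries.

\begin{description}
\item[1.] Declare every cell of $Q$ live.
\item[2.] While some form in $H$ is open:
\item[\quad 2.1.] Choose a list $S\in U^{8D}$ that is bad for the fewest live cells.
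\item[\quad 2.2.] Sort $S\cup\{0\}$ by value at $x$. Start from the list $(0)$ and insert the members of $S$ one at a time using Lemma~\ref{lem:search}.
\item[3.] Report, for each $h\in H$, its common sign on the live cells.
\end{description}

\paragraph{Correctness of the Algorithm.}
When $h$ is inserted in Step 2.2, all live cells agree on the order $g_1\le\cdots\le g_r$ of the current list, so Lemma~\ref{lem:search} applies to $h-g_1,\ldots,h-g_r$. The cell containing $x$ is always live, so the signs reported in Step 3 are those of $x$.

\paragraph{Efficiency of the Algorithm.}
Whether $T$ settles $h$ at $x$ depends only on $T$, $h$, and $x$. Beyond this, the analysis uses just three facts.
\begin{enumerate}
\item[(a)] Step 2.2 makes $O(D)+2\Delta$ queries, where $\Delta$ is the drop in $\Phi$ that it causes.
\item[(b)] After Step 2.2, every $h\in H$ that is settled at $x$ by a subset of $S$ is closed.
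\item[(c)] For every $S$ and $x$, some subset of $S$ of size at most $D$ settles all of $S$ at $x$.
\end{enumerate}
These follow from Lemma~\ref{lem:search}, the definition of settling, and Lemma~\ref{lem:klm}, respectively. The next proof is the sample compression argument of Littlestone and Warmuth~\cite{LW}.

\begin{lemma}\label{lem:bad}
The list chosen in Step 2.1 is bad for at most a $4^{-D}$ fraction of the live cells.
\end{lemma}

\begin{proof}
Fix a live cell and a point $x$ in it, and draw the $8D$ entries of $S$ independently and uniformly from $U$. Suppose $S$ is bad. By (b) and (c) there is a set $I$ of at most $D$ positions whose entries settle all of $S$ but less than half of $U$. For a fixed $I$, conditioned on the entries at $I$, this has probability at most $2^{-7D}$. There are at most $(8e)^D$ choices of $I$, so $S$ is bad with probability at most $(8e/128)^D<4^{-D}$. Averaging over the live cells proves the lemma.
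\end{proof}

If $S$ is not bad for the cell of $x$ then $|U|$ is at least halved. There are at most $1+\log m$ such rounds. Suppose instead that $S$ is bad for the cell of $x$. Every cell that survives the round would have produced the same run of Step 2.2, so $S$ is bad for every surviving cell. By Lemma~\ref{lem:bad}, $\Phi$ drops by at least $2D$. There are at most $\Phi_0/(2D)$ such rounds, where $\Phi_0$ is the initial potential. Summing (a) over all rounds and applying Lemma~\ref{lem:buck}, the number of queries is
\begin{equation}\label{eq:depth}
O(D)\cdot\left(1+\log m+\frac{\Phi_0}{2D}\right)+2\Phi_0\;=\;O(D\log m+d\log|Q|).
\end{equation}
Since $|Q|\le 2m^2$, we have proved the following.

\begin{theorem}\label{thm:compare}
Let $H$ be a set of $m\ge 2$ integer forms on $\R^d$ with $\ell_1$-norm at most $w$. Their signs can be found by a decision tree of depth $O(d\log(2w)\log m)$ whose queries lie in $H\cup(H-H)$.
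\end{theorem}

For \ThreeSUM{} the depth is $O(n\log n)$. Lemma~\ref{lem:count}, with $C$ consisting of half the variables, gives the matching lower bound. This proves Theorem~\ref{thm:main}.

\section{Degeneracy Testing, Zero Triangles, and Long Sums}\label{sect:ext}

\subsection{Sums of Constant Length}

For $k$-\LDT, treat $\alpha_0$ and the products $\alpha_jx_i$ as $kn+1$ separate variables. We need the signs of at most $n^k$ sums of $k+1$ of them, and Theorem~\ref{thm:compare} finds these in depth $O(n\log n)$. Each query involves at most $2k$ original inputs. This is the upper bound in Theorem~\ref{thm:threshold}.

\begin{proof}[Proof of Theorem~\ref{thm:others}]
Apply Theorem~\ref{thm:compare} to the triangle weights, to the forms $x_i+x_j-x_{i+j}$, to the forms $x_i+y_j-x_{i'}-y_{j'}$, and to the forms $a_{il}+b_{lj}-a_{il'}-b_{l'j}$. In each case $w\le4$ and the number of forms is polynomial in the number of variables.

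The lower bounds follow from Lemma~\ref{lem:count} with $r=\Omega(n)$. For the complete graph on $n$ vertices, let $C$ be the edges inside one half of the vertex set. For \Conv, let $C$ be the last third of the variables.
\end{proof}

\subsection{Long Sums}

The factor $\log(2w)$ in Theorem~\ref{thm:compare} matters when $k$ grows. To avoid it we use the generalized comparisons $h-\lambda h'$ of~\cite{KLM2}, with $\lambda$ drawn from a short fixed list. We also replace Lemma~\ref{lem:klm} with a maximum-volume argument, familiar from barycentric spanners~\cite{AK}.

\begin{theorem}\label{thm:ratio}
For $H$ as in Theorem~\ref{thm:compare}, the signs can be found in depth $O(d\log(md\log(2w)))$ using queries $h$ and $h-\lambda h'$, where $h,h'\in H$ and $\lambda\in\mathbb{Q}$.
\end{theorem}

\begin{proof}
Set $D=d$, $\delta=1/(32d^2)$, and $M=2dw^d$. Let $\Lambda$ consist of the powers $1,1+\delta,(1+\delta)^2,\ldots$ up to the first that is at least $M$, so $|\Lambda|=O(d^3\log(2w))$. Let $Q$ consist of the forms $\pm h$ and $\pm h\pm\lambda h'$ with $h,h'\in H$ and $\lambda\in\Lambda$.

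Change Step 2.2 as follows. Query the sign of each member of $S$, set aside those that vanish, and negate those that are negative. Sort the resulting positive forms as before. Then, for each consecutive pair $b\le b'$, apply Lemma~\ref{lem:search} to the forms $b'-\lambda b$, $\lambda\in\Lambda$. Redefine ``$T$ settles $h$ at $x$'' to mean that $T$ is linearly independent and
\begin{equation}\label{eq:settle}
h=\sum_{b\in T}\alpha_bb,\qquad\text{where } |\alpha_bb(x)|\le|h(x)| \text{ for all } b\in T .
\end{equation}
By (\ref{eq:depth}) it suffices to verify (a)--(c). Fact (a) again follows from Lemma~\ref{lem:search}.

For (c), choose a basis $T_0$ among the members of $S$ that vanish at $x$. Extend it by $T_1\subseteq S$ to a basis $T$ of the span of $S$, so as to maximize $|\det T|/\prod_{b\in T_1}|b(x)|$. The determinant is taken in fixed coordinates on the span. Let $h=\sum_{b\in T}\alpha_bb$ belong to $S$. If $h(x)=0$ then only $T_0$ appears, and (\ref{eq:settle}) holds. Otherwise, exchanging $b\in T_1$ for $h$ multiplies the maximized quantity by $|\alpha_bb(x)|/|h(x)|$, so (\ref{eq:settle}) holds again.

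For (b), suppose $T\subseteq S$ settles $h$ at $x$, and let $x'$ lie in a cell that is live after Step 2.2. Each $b\in T$ has the same sign at $x$ and $x'$. If $h(x)=0$, every term in (\ref{eq:settle}) vanishes at $x$ and hence at $x'$. Otherwise let $b^*$ be the last form in the sorted order with $\alpha_{b^*}\ne0$, and scale $x'$ by a positive number so that $b^*(x')=b^*(x)$. We claim that every $b\in T$ satisfies
\begin{equation}\label{eq:error}
|\alpha_bb(x')-\alpha_bb(x)|\le|h(x)|/(2d).
\end{equation}
We may assume $\alpha_bb(x)\neq0$. Consider the fewer than $8d$ ratios of consecutive forms between $b$ and $b^*$ in the sorted order.

If all these ratios are less than $\max\Lambda$ at $x$, each changes by at most a factor $1+\delta$ in passing to $x'$. Then (\ref{eq:error}) follows from (\ref{eq:settle}) and $(1+\delta)^{8d}-1\le1/(2d)$.

Otherwise $|b|\le|b^*|/M$ at both $x$ and $x'$. By Cramer's rule $\alpha_b/\alpha_{b^*}$ is a ratio of nonzero integer minors, so its absolute value is at most $w^d$ by Hadamard's inequality. The numbers $\alpha_bb(x)$ and $\alpha_bb(x')$ therefore have absolute value at most $w^d|\alpha_{b^*}b^*(x)|/M\le|h(x)|/(2d)$. They have the same sign, so (\ref{eq:error}) follows.

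Summing (\ref{eq:error}) over $T$ gives $|h(x')-h(x)|\le|h(x)|/2$. Thus $h$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allk}]
For $k$-\SUM{} we have $d=n$, $w=k$, and $m\le(2en/k)^k$. Since $\log n=O(k\log(n/k))$, Theorem~\ref{thm:ratio} gives depth $O(kn\log(n/k))$. For the lower bound, use Lemma~\ref{lem:count} with $|C|=\lfloor n/4\rfloor$ and $r=\binom{\lceil3n/4\rceil}{k-1}\ge(3n/(4k))^{k-1}$. For \SubsetSum, use Theorem~\ref{thm:ratio} with $m<2^n$ and $w=n$, and Lemma~\ref{lem:count} with $|C|=\lfloor n/2\rfloor$ and $r=2^{\lceil n/2\rceil}$.
\end{proof}

\section{Lower Bounds for Short Queries}\label{sect:lower}

\subsection{The Adversary}

Fix a subspace $W\subseteq\R^n$, and call a form \emph{critical} if it vanishes on $W$. We require that no difference $x_i-x_j$ with $i\ne j$ be critical. For a sequence $\varphi=(\varphi_1,\ldots,\varphi_t)$ of vectors in $\R^n$, let $\sgn_\varphi(q)$ be the sign of the first nonzero number among $q(\varphi_1),\ldots,q(\varphi_t)$, or 0 if there is none. Call another sequence $\varphi'$ of length $t$ a \emph{flip} of $\varphi$ if $\sgn_{\varphi'}(h)=-\sgn_\varphi(h)\neq0$ for some critical $h$ that is a sum of $k$ distinct variables.

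\begin{lemma}\label{lem:adversary}
Suppose $k$-\SUM{} has an $s$-linear decision tree of depth $L$. For every $\varphi$ there is a set $P$ of at most $L$ critical forms, each with at most $s$ terms, such that every flip $\varphi'$ is \emph{detected} by some $q\in P$, meaning that $\sgn_{\varphi'}(q)\ne\sgn_\varphi(q)$.
\end{lemma}

\begin{proof}
Choose $x^0\in W$ with distinct entries, at which none of the finitely many noncritical forms in the tree vanishes. Put
\[
x=\epsilon x^0+\sum_{j=1}^t\epsilon^{j+1}\varphi_j+\epsilon^{t+2}\one ,
\]
where $\one$ is the all-ones vector. For all small $\epsilon>0$ this input follows one path, and the last term ensures that it is a negative instance. Let $P$ be the set of critical linear parts of the queries on this path.

Suppose a flip $\varphi'$ is undetected, and define $x'$ from $\varphi'$ in the same way. For small $\epsilon$, the answer to a query $c+q$ at $x$ is the sign of the first nonzero member of $c$, $q(x^0)$, $\sgn_\varphi(q)$, $q(\one)$, or 0 if all vanish. The same rule holds for $x'$ and $\varphi'$. Hence $x'$ follows the same path, and by convexity so does the whole segment $xx'$. But a sum of $k$ distinct variables changes sign along this segment, so the tree rejects a positive instance.
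\end{proof}

All the inputs in this proof have distinct entries, so the lower bounds also apply when the input is a set. Both constructions below may be padded to a larger $n$ by adding variables that are unconstrained in $W$, since these occur in no critical form.

\subsection{Four Terms}

In this section the variables are the edges of a graph whose only 4-cycles are the boundaries of two adjacent triangles. A critical query can then do no more than compare adjacent triangles. The graph also has a second property: the weight of any one triangle can be changed while all the others barely move. It is the coset graph of a triangle of groups, a type of construction used in~\cite{Stallings,KO}.

\paragraph{The Group.}
Fix a prime $p\ge5$ and let $g=\lceil\log(6p)\rceil+1$. The group has two coordinates, one for each property.

Let $\mathcal{A}$ be the algebra of noncommutative polynomials over $\F_p$ in the letters $X,Y,Z$, in which a word is set to zero if it has length more than 6, or has four consecutive letters that omit one of $X,Y,Z$. The remaining words form a basis, so $\dim\mathcal{A}=O(1)$. Any two letters generate a free algebra truncated above degree 3. In such a subalgebra we write $\exp(a)=1+a+a^2/2+a^3/6$ for $a$ with no constant term.

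Next take the five-state automaton made of two directed 3-cycles through the start state, labeled $XYZ$ and $YXZ$. For a letter $A$, let $N_A$ be the $5\times5$ adjacency matrix of the arcs labeled $A$. No walk reads a letter twice in a row, so $N_A^2=0$. Every walk of length four reads all three letters. All arcs entering a given state have the same label.

For a letter $A$ and $\lambda\in\F_p$ define
\[
\kappa_A(\lambda)=\bigl(\exp(\lambda A),\;I+\lambda\zeta N_A\bigr)\;\in\;\mathcal{A}^\times\times \mathrm{GL}_5\bigl(\F_p[\zeta]/(\zeta^{3g+1})\bigr).
\]
Then $K_A=\{\kappa_A(\lambda)\mid\lambda\in\F_p\}$ is a group of order $p$. Let $\Gamma$ be generated by $K_X,K_Y,K_Z$, and let $G_{AB}$ be generated by $K_A$ and $K_B$. Note that $|\Gamma|\le p^{O(g)}=2^{O(\log^2p)}$.

The substitution $A\mapsto\zeta N_A$, $B\mapsto\zeta N_B$ is a homomorphism on the subalgebra generated by two letters $A,B$, because all products of four of these two matrices vanish. An element of $G_{AB}$ is therefore determined by its first coordinate, and we identify it with that coordinate when computing in $\mathcal{A}$. Let $\rho$ be the endomorphism of $\mathcal{A}$ that sets $Z=0$. It fixes $G_{XY}$, maps $G_{YZ}$ to $K_Y$, and maps $G_{XZ}$ to $K_X$. It follows that $G_{XY}\cap G_{YZ}=K_Y$, and likewise for the other pairs.

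\begin{lemma}\label{lem:word}
Suppose $u\in G_{XY}$, $u\ne1$, and the word $Y$ has coefficient zero in $u$. Then one of the words $X,YX,XYX,YYX$ has a nonzero coefficient in $u$, and so does its reversal. The same holds with $Z$ in place of $X$.
\end{lemma}

\begin{proof}
The Baker--Campbell--Hausdorff formula up to degree 3 has denominators dividing 12, so it holds over $\F_p$. It gives $u=\exp(\ell)$ with
\[
\ell=aX+b(XY-YX)+c(XXY-2XYX+YXX)+d(YYX-2YXY+XYY)\neq 0.
\]
The lowest-degree nonzero part of $\ell$ is also that of $u-1$, and the claim can be read off from it.
\end{proof}

\paragraph{The Graph.}
The vertices are the left cosets of $G_{XY}$, $G_{YZ}$, and $G_{XZ}$, of \emph{types} $XY$, $YZ$, and $XZ$. The edges are the left cosets of $K_X,K_Y,K_Z$. The edge $\gamma K_Y$ joins $\gamma G_{XY}$ to $\gamma G_{YZ}$, and similarly for the other letters. Since $G_{XY}\cap G_{YZ}=K_Y$, and so on, the graph is simple. It has $3|\Gamma|/p$ edges. Each $\gamma\in\Gamma$ gives a triangle, whose weight is the form
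\[
h_\gamma=x_{\gamma K_X}+x_{\gamma K_Y}+x_{\gamma K_Z}.
\]

\begin{lemma}\label{lem:cycles}
Every 3-cycle is the triangle of some $\gamma\in\Gamma$, and every 4-cycle has a chord.
\end{lemma}

\begin{proof}
Let $v_1,\ldots,v_r$ be a cycle with $r\in\{3,4\}$, and let $e_i$ join $v_i$ to $v_{i+1}$, with indices modulo $r$. A 4-cycle has two opposite vertices of the same type. We will use only facts that are symmetric in the letters, so we may assume that $v_1$ has type $XY$, that $v_2$ has type $YZ$, and, if $r=4$, that $v_3$ has type $XY$.

Choose $\gamma_i\in e_i$ and put $u_i=\gamma_{i-1}^{-1}\gamma_i$. Then $u_i$ lies in the subgroup given by the type of $v_i$, and $u_1\cdots u_r=1$. By changing $\gamma_1$ within $e_1$ and $\gamma_r$ within $e_r$, we can arrange that $\rho(u_2)=\rho(u_r)=1$. If $r=3$, applying $\rho$ to the product gives $u_1=1$. Then $\gamma_1=\gamma_3$ lies in all three vertices, as required.

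If $r=4$, applying $\rho$ gives $u_3=u_1^{-1}$, so $u_1u_2=u_4^{-1}u_1$. Write $u_1=\kappa'u\kappa$ as follows. If $v_4$ has type $YZ$, take $\kappa'=1$. If $v_4$ has type $XZ$, take $\kappa'\in K_X$ so that the word $X$ has coefficient zero in $u$. In both cases take $\kappa\in K_Y$ so that the word $Y$ has coefficient zero in $u$. Then
\[
uu'=u''u,\qquad\text{where } u'=\kappa u_2\kappa^{-1}\text{ and }u''=\kappa'^{-1}u_4^{-1}\kappa'.
\]
Here $u'\in G_{YZ}$ and $\rho(u')=1$. Also $u'\neq1$, since $e_1$ and $e_2$ are distinct cosets of $K_Y$. The element $u''$ uses only the two letters in the type of $v_4$.

Suppose $u\ne1$. By Lemma~\ref{lem:word}, $u$ contains a word $\alpha\in\{X,YX,XYX,YYX\}$ and $u'$ contains a word $\beta\in\{Z,ZY,ZYZ,ZYY\}$. Any four consecutive letters of $\alpha\beta$ include the junction $XZ$ and a neighboring $Y$, so $\alpha\beta\ne0$ in $\mathcal{A}$. This word splits in only one way into a word in $X,Y$ followed by a word in $Y,Z$. Its coefficient in $uu'$ is therefore nonzero. For it to occur in $u''u$, some word of $u''$ must begin with $\alpha Z$, because $u$ contains no $Z$. If $v_4$ has type $YZ$ this is impossible, as $\alpha$ contains $X$. If $v_4$ has type $XZ$ it is also impossible, as then $\alpha\neq X$ and so $\alpha$ contains $Y$.

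Thus $u=1$, and the element $\gamma_4\kappa'=\gamma_1\kappa^{-1}$ lies in both $e_4$ and $e_1$. These distinct edges are two sides of its triangle, whose third side joins $v_2$ to $v_4$.
\end{proof}

Orient the edges by type, $XY\to YZ\to XZ\to XY$. Let $W$ consist of the weightings $x_e=\pi(\mathrm{head}(e))-\pi(\mathrm{tail}(e))$, where $\pi$ is any real function on the vertices. The critical forms are exactly the circulations. They include every $h_\gamma$. In a simple graph, a nonzero circulation on at most four edges is supported on a 3-cycle or a 4-cycle, and is determined by that cycle up to a scalar. In particular no difference of two variables is critical, and Lemma~\ref{lem:cycles} gives the following.
\begin{quote}
$(*)$ Every critical form with at most four terms is a multiple of some $h_\gamma$, or of some $h_\gamma-h_{\gamma'}$ where $\gamma\ne\gamma'$ lie in a common edge.
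\end{quote}

\begin{lemma}\label{lem:peak}
For each $\gamma\in\Gamma$ there is a weighting $f_\gamma$ with $|h_\gamma(f_\gamma)-1|\le2^{-g}$ and $|h_{\gamma'}(f_\gamma)|\le2^{-g}$ for all $\gamma'\ne\gamma$.
\end{lemma}

\begin{proof}
By left translation it suffices to treat $\gamma=1$. As $f$ ranges over all weightings, the elements $\sum_{\gamma'}h_{\gamma'}(f)\gamma'$ of the group algebra $\R[\Gamma]$ range over the space $\mathcal{M}$ spanned by the sums of left cosets of $K_X,K_Y,K_Z$.

For a word $\sigma=A_1\cdots A_\ell$, let $\mu(\sigma)$ be the probability that an $\ell$-step uniform random walk from the start state reads $\sigma$. Put
\[
[\sigma]=\prod_{j=1}^{\ell}\;\sum_{\lambda\ne0}\kappa_{A_j}(\lambda)
\qquad\text{and}\qquad
F_\ell=\sum_{|\sigma|=\ell}\mu(\sigma)[\sigma].
\]
Since $\mu(\sigma)=\sum_A\mu(\sigma A)$, we have
\[
F_\ell+F_{\ell+1}=\sum_{|\sigma|=\ell}\sum_A\mu(\sigma A)\,[\sigma]\sum_{\kappa\in K_A}\kappa\;\in\;\mathcal{M}.
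\]
Taking an alternating sum, and using $F_0=1$, shows that $1-(-1)^{3g}F_{3g}\in\mathcal{M}$. Every readable word of length $3g$ has $\mu=2^{-g}$. It remains to show, for each $\ell\le3g$, that the products $\kappa_{A_1}(\lambda_1)\cdots\kappa_{A_\ell}(\lambda_\ell)$ are distinct, where $A_1\cdots A_\ell$ is readable from the start state and all $\lambda_j\ne0$.

In the matrix coordinate of such a product, the row of the start state has degree exactly $\ell$ in $\zeta$. Its leading coefficient is a nonzero multiple of the unit vector of the state reached. Two equal products of length $\ell\ge1$ therefore have the same last letter $A$, say with parameters $\lambda$ and $\lambda'$. Multiply both on the right by $\kappa_A(-\lambda)$. The row of the first now has degree $\ell-1$, while that of the second has degree $\ell$ unless $\lambda'=\lambda$. So the last factors agree, and we finish by induction.
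\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $c_A(\gamma)\in\{0,\ldots,p-1\}$ be the coefficient of the letter $A$ in the first coordinate of $\gamma$. The function $c_A$ is injective on each coset of $K_A$ and constant on each coset of the other two groups $K_B$. Hence there is a weighting $\varphi$ with
\[
h_\gamma(\varphi)=1+c_X(\gamma)+c_Y(\gamma)+c_Z(\gamma)\qquad\text{for all }\gamma .
\]
These weights lie in $[1,3p-2]$, and two triangles with a common edge differ in weight by at least 1.

Apply Lemma~\ref{lem:adversary} to $\varphi$, with $t=1$. For $\gamma\in\Gamma$ let $\varphi'=\varphi-3pf_\gamma$. Since $3p2^{-g}<1/2$, we have $h_\gamma(\varphi')<0$, while every other triangle changes weight by less than $1/2$. So $\varphi'$ is a flip, and a form in $(*)$ detects it only if one of its at most two triangles is that of $\gamma$. The depth is therefore at least $|\Gamma|/2$, which is $p/6$ times the number of edges.

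Given a large $n$, choose a prime $p=2^{\Theta(\sqrt{\log n})}$ for which the graph has at most $n$ edges. Take as many disjoint copies as fit in $n$ variables, and pad. The argument applies unchanged to the union, which has at least $n/2$ edges. The depth is at least $np/12$.
\end{proof}

\subsection{Fewer Than $2k$ Terms}

A 5-linear tree can compare a triangle with any multiple of an adjacent one, so we need a different input. We will place the sums at $\log^{1+c}n$ infinitesimal scales and force $\Omega(n)$ queries at each scale. The use of characters to separate the scales resembles their use in matching vector codes~\cite{Efremenko}.

\paragraph{The Construction.}
Fix $k\ge3$ and let $N=k^{4k}$. By the deletion method of Erd\H{o}s~\cite{Erdos}, there is a $c>0$ such that for all large $\nu$ some bipartite graph $G=(V,E)$ has $\nu$ vertices, at least $\nu^{1+c}$ edges, and girth at least $4N+5$. We use $n=k^\nu$ variables $x_z$, indexed by $z\in\Z_k^V$. Write $\one_v$ and $\one_B$ for the indicator vectors of a vertex and of a vertex set.

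A \emph{coloring} is a vector $y\in\Z_k^V$. It is \emph{proper} if no edge is monochromatic. The \emph{base coloring} is 0 on the left side of $G$ and 1 on the right. Let $\omega$ be a primitive $k$th root of unity, and let $\chi_y(z)=\omega^{\ip{y,z}}$. Define $W$ to be the span of the real and imaginary parts of the $\chi_y$ with $y$ proper. The base coloring stays proper if one left vertex is recolored $-1$, or one right vertex is recolored 2. Hence these characters separate the points of $\Z_k^V$, and no difference of two variables is critical.

Consider an edge $e=ij$ with $i$ on the left. Let $Y_e$ be the set of colorings in which $e$ is the only monochromatic edge, and which differ from the base coloring on at most one vertex at distance more than 2 from $\{i,j\}$. One of them is $y_e$, obtained from the base coloring by giving both $i$ and $j$ the color $-1$. Let $W_e$ be the span of the real and imaginary parts of the $\chi_y$ with $y\in Y_e$. The form
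\[
h_{e,z}=\sum_{\lambda\in\Z_k}x_{z+\lambda(\one_i-\one_j)}
\]
is a sum of $k$ distinct variables. Its value at $\chi_y$ is $k\chi_y(z)$ if $y(i)=y(j)$, and 0 otherwise. Thus $h_{e,z}$ is critical, vanishes on $W_{e'}$ for $e'\ne e$, and equals $kx_z$ on $W_e$.

The next two lemmas say that $W_e$ is rich, but that a short critical form sees only one coordinate of it.

\begin{lemma}\label{lem:rich}
If $\ip{y,z}$ is the same for all $y\in Y_e$, then $z(v)=0$ for every $v\notin\{i,j\}$.
\end{lemma}

\begin{proof}
We modify $y_e$ without leaving $Y_e$. If $v$ is adjacent to neither $i$ nor $j$, recolor it from 0 to $-1$ or from 1 to 2, according to its side. This shows $z(v)=0$. If $v$ is adjacent to $i$, recolor $v$ with 0 and its other neighbors with $-1$. If $v$ is adjacent to $j$, recolor $v$ with 1 and its other neighbors with 2. Since $G$ has no cycles of length 3 or 4, those other neighbors are adjacent to neither $i$ nor $j$. The new coloring is therefore in $Y_e$, and $z$ vanishes on those neighbors by the first case. The color of $v$ changed by $\pm1$, so $z(v)=0$.
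\end{proof}

\begin{lemma}\label{lem:slice}
Let $q$ be a critical form with at most $2k-1$ terms. For each edge $e$ there are $\alpha\in\R$ and $z\in\Z_k^V$ such that $q=\alpha x_z$ on $W_e$.
\end{lemma}

\begin{proof}
Write $q=\sum_l\alpha_lx_{z_l}$ and $e=ij$. For $B\subseteq V$ let $\tau(B)=(\ip{\one_B,z_l})_l$, which takes at most $k^{2k-1}$ values. Let $L_r$ be the set of vertices at distance $r$ from $i$ in $G-e$, and let $B_r=L_0\cup\cdots\cup L_r$. By the pigeonhole principle, some $k+1$ of the radii $r=4,8,\ldots,4N$ have the same pair $(\tau(B_r),\tau(L_r))$. Call this pair $(\sigma,\sigma')$.

The \emph{windows} $L_{r-1}\cup L_r\cup L_{r+1}$ of these radii are disjoint. In $G-e$ the vertex $j$ is at distance at least $4N+4$ from $i$, so all the windows lie at distance more than 2 from $\{i,j\}$. Given $y\in Y_e$, we can therefore pick $k$ of the radii, $r_1<\cdots<r_k$, on whose windows $y$ is the base coloring. The three layers of each such window have colors $1,0,1$. For nonzero $b\in\Z_k$ define
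\[
y^b=\begin{cases}
y+b\one_{B_{r_1}}&\text{if }b\ne1,\\
y+\one_{B_{r_1}}-\one_{L_{r_1}}-\cdots-\one_{L_{r_k}}&\text{if }b=1.
\end{cases}
\]
Each $y^b$ is proper. Indeed, the color of $i$ changes and that of $j$ does not, so $e$ is repaired. If $b\neq1$, the only other edges affected by the shift join $L_{r_1}$ to $L_{r_1+1}$, and their ends have colors $b$ and 1. If $b=1$, the first window has colors $2,0,1$, the other $k-1$ have colors $1,-1,1$, and no further edge is affected.

Since $k\sigma'=0$, in both cases $\ip{y^b,z_l}=\ip{y,z_l}+b\sigma_l$. Split $q$ into the $k$ forms $q_a=\sum_{l:\sigma_l=a}\alpha_lx_{z_l}$, for $a\in\Z_k$. These do not depend on $y$. As $q$ is critical,
\[
\sum_{a\in\Z_k}\omega^{ab}q_a(\chi_y)=q(\chi_{y^b})=0\qquad\text{for all }b\ne0 .
\]
By Fourier inversion the $k$ numbers $q_a(\chi_y)$ are equal. This holds for all $y\in Y_e$, so $q=kq_a$ on $W_e$ for every $a$. Since $q$ has fewer than $2k$ terms, some $q_a$ has at most one.
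\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:threshold}]
Choose a complex $\theta$ such that $\operatorname{Re}(\theta\omega^a)\ne0$ for all $a$. Let $\varphi_e=\operatorname{Re}(\theta\chi_{y_e})$, a vector in $W_e$ with no zero entry. Order the edges arbitrarily and apply Lemma~\ref{lem:adversary} to $\varphi=(\varphi_e)_{e\in E}$.

For $e=ij$, call a coset of $\Z_k\one_i+\Z_k\one_j$ an \emph{$e$-plane}. We construct one flip for each edge $e$ and each of the $n/k^2$ $e$-planes $\Pi$. Since $y_e(i)=-1$, the character $\chi_{y_e}$ takes all its values on $\Pi$. So some $z^*\in\Pi$ minimizes $|\varphi_e|$ over all of $\Z_k^V$. Let $J(z)$ be the average of $\operatorname{Re}\chi_y(z-z^*)$ over $y\in Y_e$. Then $J\in W_e$ and $J(z^*)=1$, and by Lemma~\ref{lem:rich} we have $|J(z)|<1$ for all $z\notin\Pi$. For small $\eta>0$ the vector
\[
\varphi'_e=\varphi_e-(1+\eta)\,\varphi_e(z^*)\,J\;\in\;W_e
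\]
has the opposite sign to $\varphi_e$ at $z^*$, and the same sign everywhere outside $\Pi$. Replacing $\varphi_e$ by $\varphi'_e$ reverses $\sgn_\varphi(h_{e,z^*})$, so it gives a flip.

Now consider $q\in P$. For each edge $e$ fix a representation $q=\alpha_ex_{z_e}$ on $W_e$, using Lemma~\ref{lem:slice}. Note that $q(\varphi_e)\ne0$ exactly when $\alpha_e\ne0$. Hence $q$ can detect the flip for $(e,\Pi)$ only if $e$ is the first edge with $\alpha_e\ne0$ and $\Pi$ contains $z_e$. Each $q$ thus detects at most one of our flips, and the depth is at least
\[
|E|\,n/k^2=\Omega(n\log^{1+c}n).
\]
For general $n$, round down to a power of $k$ and pad.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

The counting lower bound is tight for \ThreeSUM, for $k$-\SUM, and for \SubsetSum. For fixed $k\ge3$, queries with $2k$ terms are exactly what is needed to meet it.

Two questions remain. First, we have not determined the 4-linear or 5-linear complexity of \ThreeSUM. Both are $\omega(n\log n)$ and $\tilde O(n^{3/2})$, and we do not know whether either is $n^{1+o(1)}$. Second, our trees choose their queries by counting cells in a high-dimensional arrangement, which we cannot do efficiently. It would be interesting to have a polynomial time \ThreeSUM{} algorithm that makes only $O(n\log n)$ linear queries.

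\end{document}
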